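\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathrm{C}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\BP}{\mathrm{BPP}}
\newcommand{\PS}{\mathrm{PSPACE}}
\newcommand{\EX}{\mathrm{EXP}}
\newcommand{\AQ}{\mathrm{AQ}}
\newcommand{\Rob}{\mathrm{Rob}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\rd}[2]{\lfloor #1\rfloor_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{The robust computational power of random strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which languages belong to $\BP^D$ for every dense set $D$ of Kolmogorov-random strings. If ``random'' means $\C(x)\ge |x|^\alpha$ with $0<\alpha\le 1/2$, they form exactly $\PS$. If it means $\C(x)\ge\alpha|x|$ with $0<\alpha<1$, they are exactly the languages accepted by alternating machines in polynomial space and time $n^{O(\log n)}$. The second class also consists of the decidable languages that have honest randomized reductions to approximating $\C$, for any additive error between $\omega(\log^2|x|)$ and $|x|/3$. These characterizations do not depend on the decompressor and allow unlimited adaptivity. In particular, they settle the fully adaptive case, left open by Gutfreund and Vadhan, of black-box reductions to breaking a generator with at least quadratic stretch.
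\end{abstract}

\section{Introduction}

The Kolmogorov complexity $\C(x)$ measures how many bits a computer needs in order to reproduce the string $x$. A string is regarded as random when its complexity is comparable with its length. To turn this idea into a set $R$ of random strings, one has to pick a decompressor, a variant of complexity and a threshold; see~\cite{suv} for background.

What does an efficient algorithm gain from the oracle $R$? It was proved in~\cite{abkmr} that $\PS\subseteq\PP^R$, and Hirahara~\cite{sh} raised this bound to $\EX^{\mathrm{NP}}$. For prefix complexity, the languages that lie in $\PP^R$ for all decompressors belong to $\mathrm{EXPSPACE}$~\cite{afg,crelm}. For plain complexity the choice of decompressor is decisive. Answering a question of Allender~\cite{ea}, Milovanov constructed one universal decompressor for which the halting problem is in $\PP^R$~\cite{m1}, and another for which it is not~\cite{m2}.

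The reductions of~\cite{sh,m1} read the complexity of a string with logarithmic or constant precision. The randomized reduction from $\PS$ needs much less: many strings are random, and well compressible strings are not. We ask what follows from these two properties alone. Call a set \emph{dense} if it contains at least half of the strings of every sufficiently large length. For a threshold function $\theta$ put
$$R_\theta:=\{x : \C(x)\ge\theta(|x|)\},\qquad
\Rob(\theta):=\bigcap_{\text{dense }D\subseteq R_\theta}\BP^D .$$

{\bf Question.} Which languages belong to $\Rob(\theta)$? Does $\EX$ lie in this class?
\vspace{0.5em}

The same question arises in derandomization, because a dense subset of $R_\theta$ breaks every computable generator with a short seed. Black-box reductions from $\PS$ to breaking a generator follow from~\cite{iw,tv}, while the argument of~\cite{iw} for $\EX$ is not black-box.

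The known limits on such reductions restrict adaptivity. Gutfreund and Vadhan~\cite{gv} proved the upper bound $\PS$ for reductions in which queries of one length never occur at different levels of adaptivity, and left the general case open. Hirahara and Watanabe~\cite{hw} studied nonadaptive reductions to dense sets of random strings. Saks and Santhanam~\cite{ss} showed that a decidable language with an honest nonadaptive reduction to approximating complexity within $\omega(\log|x|)$ is in $\mathrm{AM}\cap\mathrm{coAM}$; see also~\cite{aht}. For unrestricted reductions to dense sets, the best upper bound we know of is $\mathrm{S}_2^{\exp}\supseteq\EX^{\mathrm{NP}}$, which comes from viewing them as nonadaptive exponential-time reductions~\cite{sh2}.

Denote by $\AQ$ the class of languages accepted by alternating Turing machines that run simultaneously in polynomial space and time $n^{O(\log n)}$. These are the problems described by games with polynomial-size positions and $n^{O(\log n)}$ moves. Standard simulations~\cite{cks} give
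$$\PS\cup\mathrm{DTIME}(n^{O(\log n)})\subseteq\AQ\subseteq\EX\cap\mathrm{DSPACE}(n^{O(\log n)}).$$
So $\AQ$ is presumably larger than $\PS$ and smaller than $\EX$, although neither separation is known.

We answer the question as follows.

\begin{theorem}\label{lin}
If $\theta(m)=\alpha m$ with $0<\alpha<1$, then $\Rob(\theta)=\AQ$.
\end{theorem}

\begin{theorem}\label{pol}
If $\theta(m)=m^\alpha$ with $0<\alpha\le 1/2$, then $\Rob(\theta)=\PS$.
\end{theorem}

Both inclusions of Theorem~\ref{lin} are new, as is the upper bound of Theorem~\ref{pol}. The upper bounds use only the number of nonrandom strings, so they apply to all generators.

\begin{corollary}\label{gen}
Let $G_m\colon\{0,1\}^{s(m)}\to\{0,1\}^m$ be arbitrary functions. Suppose that $L\in\BP^D$ for every oracle $D$ that distinguishes the output of $G_m$ from a uniform string with advantage at least $1/2$ for all large $m$. If $s(m)\le\sqrt m$, then $L\in\PS$. If $s(m)\le\alpha m$ for a constant $\alpha<1$, then $L\in\AQ$.
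\end{corollary}

Thus the theorem of Impagliazzo and Wigderson for $\EX$ has no black-box proof of this kind, however adaptive, unless $\EX=\PS$.

An oracle that approximates the value of $\C$ gives more information than a dense set, but it leads to the same class. An \emph{$e$-approximation} is a function $F$ from strings to natural numbers such that $|F(q)-\C(q)|\le e(|q|)$ for all $q$. An oracle machine is \emph{honest} if, for some $\eta>0$, its queries on inputs of length $n$ have length at least $n^\eta$.

\begin{theorem}\label{apx}
Let $e(m)=\omega(\log^2m)$ and $e(m)\le m/3$ for large $m$. A decidable language belongs to $\AQ$ if and only if some honest probabilistic polynomial-time machine decides it, with error at most $1/3$, given any $e$-approximation as an oracle.
\end{theorem}

Decidability and honesty are assumed here as in~\cite{ss,aht}. We do not determine the class for errors between $\omega(\log m)$ and $O(\log^2 m)$, or for thresholds $m^\alpha$ with $1/2<\alpha<1$.

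Here is the idea of the lower bound. Consider a computation with $T$ stages, each of exponential size. With the help of $D$ one can pass from a succinct certificate for stage $s$ to one for stage $s+1$ in polynomial time. This is the bootstrapping method of~\cite{iw,tv} (see also~\cite{ct}), and it handles polynomial $T$.

To go faster, we feed a record of the stages visited so far to a pseudorandom generator. By the hybrid argument, $D$ yields a short list of guesses for the next entry of the record. We check all the guesses, jump to the furthest correct one, and make one more step. The oracle then never guesses the next entry, which is possible only if the record has high complexity. But a record with short jumps has low complexity. Hence the oracle is forced to supply long jumps. Keeping one record for each of $O(\log n)$ digits of $s$, we pass $n^{O(\log n)}$ stages in polynomial time. Trying all values of logarithmically many advice bits and then checking the candidates is an idea from~\cite{sh}.

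For the upper bound we play the role of the oracle. As in~\cite{gv,hw,ss}, we mark as nonrandom the queries that are asked too often. The difficulty is that a new mark may contradict earlier answers. It is harmless when the probability of the query has just jumped, but an adaptive reduction can increase this probability slowly. We therefore divide the computation recursively into halves. Each interval is rehearsed several times, and the queries that grew in earlier rehearsals are marked in advance in later ones. Then we use one rehearsal at random. The rehearsals resemble fictitious play, and their nesting resembles the algorithms for swap regret in~\cite{ddfg,pr}; no result from there is needed.

Section~\ref{sec_def} fixes the notation and the standard tools. Section~\ref{sec_prep} prepares the subroutines of the reduction, which is given in Section~\ref{sec_alg} and analyzed in Section~\ref{sec_cor}. Section~\ref{sec_mark} defines the marking procedure. It is applied to dense sets in Section~\ref{sec_up} and to approximations in Section~\ref{sec_apx}.

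\section{Definitions and standard tools}\label{sec_def}

Fix any universal decompressor $U$ and let $\C(q)=\min\{|p|:U(p)=q\}$. We need two properties of $\C$:
\begin{itemize}
\item for each integer $k$, fewer than $2^k$ strings have complexity less than $k$;
\item if a fixed algorithm obtains $q$ from a string of length $k$, then $\C(q)\le k+O(1)$.
\end{itemize}
A logarithmic term in the second property would do no harm, so all the results hold for prefix complexity too.

Logarithms are binary. The input is $x$, and its length $n$ is assumed to be large; the remaining inputs are handled by a table. ``With high probability'' means with probability $1-2^{-\Omega(n)}$. A \emph{$D$-circuit} is a deterministic Boolean circuit with oracle gates for $D$.

\begin{lemma}\label{rec}
Suppose that a deterministic recursive procedure has arguments and results of length $\poly(n)$, that each call uses space $\poly(n)$ apart from its subcalls, and that the recursion depth is at most $K$. Then an alternating machine can verify its result in space $\poly(n)$ and time $K\cdot\poly(n)$.
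\end{lemma}
\begin{proof}
Regard each subcall as a single step, so that a call lasts at most $2^{\poly(n)}$ steps. To verify the result of a call, guess its middle configuration, choose one half universally, and repeat. After polynomially many rounds a claim about one step remains. An ordinary step is checked directly. If the step is a subcall, we keep only its arguments and its claimed result, and start again. This happens at most $K$ times on every branch.
\end{proof}

Let $\F$ be a field of size $2^\kappa$. The degree of a polynomial means its total degree. For $P\colon\F^w\to\F$, let $\bar P(y,\gamma)$ be the inner product modulo $2$ of the binary representations of $P(y)$ and $\gamma\in\F$. This is a Boolean function of $\kappa(w+1)$ bits.

\begin{fact}\label{codes}
There is a constant $c_0\ge1$ with the following property. Let $w,d,1/\varepsilon,|\F|\le\poly(n)$ and $|\F|\ge(2dw/\varepsilon)^{c_0}$. Each task below has a probabilistic polynomial-time algorithm with oracle $g$.
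\begin{enumerate}
\item \emph{Low-degree test}~\cite{rs,fs}. Accept every polynomial $g\colon\F^w\to\F$ of degree at most $d$. Reject with high probability if $g$ differs from each such polynomial on more than $1/100$ of the points.
\item \emph{Self-correction}~\cite{gs}. If $g$ differs from a polynomial $P$ of degree at most $d$ on at most $1/100$ of the points, output with high probability an oracle circuit that computes $P$ everywhere from $g$.
\item \emph{Local list decoding}~\cite{stv}. For Boolean $g$, output a list of oracle circuits. For each $P$ of degree at most $d$ such that $\bar P$ agrees with $g$ on at least a $1/2+\varepsilon$ fraction of the inputs, with high probability some circuit in the list computes $P$ everywhere from $g$.
\end{enumerate}
\end{fact}

The last two items are usually stated for randomized decoders. The circuits are obtained by reducing the error below $2^{-n}|\F|^{-w}$ and fixing the coins at random.

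\section{Preliminary lemmas}\label{sec_prep}

In this section $\theta(m)$ is $\alpha m$ or $m^\alpha$, the set $D\subseteq R_\theta$ is dense, and $L\in\AQ$.

\subsection{Certificates}

Unroll the alternating computation on $x$ into a circuit that has a gate for each pair (remaining time, configuration). Replace its AND gates, OR gates and constants by small NAND circuits. The result has the following form.

Gates are named by strings $u\in\{0,1\}^v$ with $v=\poly(n)$. Each gate has a \emph{layer} in $\{0,\dots,T\}$, where $T\le n^{O(\log n)}$; for $L\in\PS$ we can take $T\le\poly(n)$. A gate either has no inputs and value $0$, or has two inputs in smaller layers and computes their NAND. The layer and the inputs of $u$ are computable from $x,u$ in polynomial time. A designated gate has value $1$ if and only if $x\in L$.

We use the arithmetization familiar from~\cite{bfl,gkr}. For $0\le s\le T$, let $f_s$ be the multilinear polynomial in $v$ variables over $\F$ whose value at $u\in\{0,1\}^v$ is the value of gate $u$ if its layer is at most $s$, and $0$ otherwise. In particular $f_0=0$.

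The Cook--Levin construction gives a polynomial-size 3-CNF $\varphi_s(z)$ in $k$ variables $z=(u,u',u'',u''')$, with $k$ independent of $s$. If gate $u$ has layer at most $s$ and ordered inputs $u',u''$, exactly one $u'''$ satisfies it; otherwise none does. We identify $\varphi_s$ with the product of the cubic polynomials that represent its clauses. Put $\eq(y,u)=\prod_i(y_iu_i+(1-y_i)(1-u_i))$, and for a polynomial $f$ define
$$(\Gamma_sf)(y):=\sum_{z\in\{0,1\}^k}\eq(y,u)\,\varphi_s(z)\,\bigl(1-f(u')f(u'')\bigr).$$

\begin{lemma}\label{fix}
If $s\le t+1$, then $\Gamma_sf_t=f_s$. If $\Gamma_sf=f$, then $f=f_s$.
\end{lemma}
\begin{proof}
The polynomial $\Gamma_sf$ is multilinear. At a gate of layer at most $s$ with inputs $u',u''$ it equals $1-f(u')f(u'')$, and at every other gate it equals $0$. This gives the first claim directly, and the second by induction on the layer.
\end{proof}

For $0\le i\le k$, let $A_i^{s,t}(y,z)$ be the sum that defines $\Gamma_sf_t$, taken only over $z_{i+1},\dots,z_k\in\{0,1\}$. It is a polynomial in $y,z_1,\dots,z_i$. We have $A_0^{s,t}=\Gamma_sf_t$. One value of $A_k^{s,t}$ is computed from two values of $f_t$, and one value of $A_{i-1}^{s,t}$ is the sum of two values of $A_i^{s,t}$.

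Fix distinct points $\xi_0,\dots,\xi_{k+n}\in\F$. The \emph{certificate} of stage $s$ is the polynomial $P_s(\xi,y,z)$, obtained by interpolation in $\xi$, for which
$$P_s(\xi_i,y,z)=A_i^{s,s}(y,z)\ \ (0\le i\le k),\qquad
P_s(\xi_{k+i},y,z)=\text{bit $i$ of }s\ \ (1\le i\le n).$$
Thus $P_s$ gives access to both $s$ and $f_s$.

We call the polynomials $P_s$ and $A_i^{s,t}$ \emph{simple}, and regard all of them as polynomials in $w=1+v+k$ variables. Each of them is computable from a description of $O(n)$ bits. Their degrees are at most some $d=\poly(n)$ with $d\ge k+n$. The numbers $w$ and $d$ do not depend on $\F$.

Put $\ell=n(w+1)$. Every query to $D$ below has length between $n$ and a polynomial bound $m_{\max}$, which is chosen without reference to $\F$. We take a field of polynomial size $2^\kappa\ge(8dwm_{\max})^{c_0}$. Since $\kappa\le n$, each $\bar P$ has at most $\ell$ input bits.

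\subsection{The generator}

We need sets $E_1,\dots,E_{m_{\max}}$ of size $\kappa(w+1)$, in a universe of size at most $2\ell^2$, whose pairwise intersections have size at most a constant $c_1$. As in~\cite{nw}, take a prime $p$ between $\ell$ and $2\ell$, and use the graphs of distinct polynomials of degree at most $c_1$ over $\F_p$ on $\kappa(w+1)$ fixed points.

For a length $m$ and polynomials $Q_1,\dots,Q_i$ with $i\le m$, define
$$\Phi_m(Q_1,\dots,Q_i):=\Pr_{\sigma,r}\bigl[\bar Q_1(\sigma|_{E_1})\cdots\bar Q_i(\sigma|_{E_i})\,r_{i+1}\cdots r_m\in D\bigr].$$
Here the seed $\sigma\in\{0,1\}^{2\ell^2}$ and the bits $r_j$ are uniform. By density, $\Phi_m$ is at least $1/2$ on the empty sequence. For a sequence of length $m$, it is $0$ if all the strings produced have complexity less than $\theta(m)$.

Fix a \emph{block length} $b=O(\log n)$, and write $P^{(\nu)}$ for $\nu$ copies of $P$. Let $\mathbf Q=(Q_1,\dots,Q_i)$ with $i+b\le m$. We say that $P$ is \emph{exposed after} $\mathbf Q$ if for some $\nu\in\{1,\dots,b\}$
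$$\Phi_m(\mathbf Q,P^{(\nu-1)})-\Phi_m(\mathbf Q,P^{(\nu)})\ge\frac1{2m}.$$

\begin{lemma}\label{list}
Given $m$ and oracle access to $D,Q_1,\dots,Q_i$, one can compute in probabilistic polynomial time a list of $D$-circuits with the following property. For each simple $P$ that is exposed after $\mathbf Q$, with high probability the list contains a circuit for $P$. The circuits have no gates for $Q_1,\dots,Q_i$.
\end{lemma}
\begin{proof}
Let $P$ be exposed with parameter $\nu$, and put $j=i+\nu$. Form the random string from the definition of $\Phi_m(\mathbf Q,P^{(\nu-1)})$. Guess that $\bar P(\sigma|_{E_j})$ equals $r_j$ if this string is outside $D$, and $1-r_j$ otherwise. The guess is correct with probability
$$\tfrac12+\Phi_m(\mathbf Q,P^{(\nu-1)})-\Phi_m(\mathbf Q,P^{(\nu)})\ge\tfrac12+\tfrac1{2m}.$$
Fix at random the bits $r_j,\dots,r_m$ and the bits of $\sigma$ outside $E_j$. With probability at least $1/(2m)$, the guess becomes a function $g$ of $\sigma|_{E_j}$ that agrees with $\bar P$ on at least a $1/2+1/(4m)$ fraction of the inputs.

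After the fixing, each of the first $j-1$ bits of the string depends on at most $c_1$ bits of $\sigma|_{E_j}$, so it is given by a table of at most $2^{c_1}$ bits. We compute the first $i$ tables using the oracles. The other $\nu-1$ tables contain at most $b2^{c_1}=O(\log n)$ bits in total, and we try all possibilities. One of the resulting $D$-circuits computes $g$.

Do this for every $\nu\le b$ and for $2mn$ independent fixings. Apply Fact~\ref{codes}(3) with $\varepsilon=1/(4m)$ to every circuit obtained, and merge the lists.
\end{proof}

The next two lemmas are the bootstrapping argument of~\cite{iw,tv} in our notation.

\begin{lemma}\label{learn}
Given oracle access to $D$ and to a simple polynomial $P$, one can find in polynomial time, with high probability, a $D$-circuit for $P$. Its size is bounded by a fixed polynomial in $n$.
\end{lemma}
\begin{proof}
Take $b=1$ and $m=\poly(n)$ with $\theta(m)\ge3\ell^2$. The strings produced from $P^{(m)}$ have complexity at most $2\ell^2+O(n)<\theta(m)$, so $\Phi_m(P^{(m)})=0$. Hence $P$ is exposed after $P^{(i)}$ for some $i<m$. Compute the lists of Lemma~\ref{list} for all $i$. Choose a circuit that agrees with $P$ on $100n$ random points, and apply self-correction to it.
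\end{proof}

\begin{lemma}\label{step}
Given $s,t\le T$ with $s\le t+1$, and oracle access to $D$ and $f_t$, one can find in polynomial time, with high probability, a $D$-circuit for $P_s$. Its size is bounded by a fixed polynomial in $n$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{learn} to $A_k^{s,t},A_{k-1}^{s,t},\dots,A_0^{s,t}$ in turn. The first of these is evaluated using $f_t$, and each later one using the circuit just found. The sizes do not grow during this process. By Lemma~\ref{fix}, the last circuit computes $f_s$. Repeat with $t=s$ to get circuits for all $A_i^{s,s}$, and interpolate.
\end{proof}

Certificates can be checked, by the method of~\cite{bfl}.

\begin{lemma}\label{check}
There is a probabilistic polynomial-time algorithm with oracle $D$ that takes a $D$-circuit $G$ and either rejects or returns a number $s\le T$ together with a $D$-circuit. With high probability both of the following hold:
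\begin{itemize}
\item if it does not reject, the returned circuit computes $f_s$;
\item if $G$ computes $P_t$, it does not reject and $s=t$.
\end{itemize}
\end{lemma}
\begin{proof}
Read $s$ from the values $G(\xi_{k+i},0,0)$, and reject unless they encode a number at most $T$. Apply the low-degree test with degree $v$ to $y\mapsto G(\xi_0,y,0)$. If it passes, self-correction gives a circuit which, with high probability, computes some polynomial $f$ of degree at most $v$.

Choose a random $y\in\F^v$ and run the sum-check protocol~\cite{lfkn} for the claim $f(y)=(\Gamma_sf)(y)$. In round $i$, after the challenges $z_1,\dots,z_{i-1}$, the prover's polynomial is obtained by interpolating
$$X\mapsto G(\xi_i,y,z_1,\dots,z_{i-1},X,0,\dots,0)$$
at $d+1$ fixed points. Repeat the protocol $n$ times independently. If all runs accept, return $s$ and the circuit for $f$.

If $G$ computes $P_s$, then $f=f_s$ and these are the messages of the honest prover. If $f\ne f_s$, then $f\ne\Gamma_sf$ by Lemma~\ref{fix}, so the claim is true for at most a $v/|\F|$ fraction of the points $y$. The protocol accepts a false claim with probability at most $kd/|\F|$. Thus each run accepts with probability at most $1/2$.
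\end{proof}

\section{Algorithm}\label{sec_alg}

Now let $\theta(m)=\alpha m$. Put $a=\lceil\log n\rceil$ and $N=2^a$, and let $J$ be the least integer with $N^J>T$. Then $J=O(\log n)$. Write $\rd tj=N^j\lfloor t/N^j\rfloor$ for the number $t$ with its last $j$ digits in base $N$ set to zero. For $0\le j<J$ put
$$b=\lceil30a/\alpha\rceil,\qquad n_j=2^{J-j}\ell^2,\qquad m_j=b\,n_j .$$
All these numbers are polynomially bounded.

For each level $j<J$ the algorithm keeps a \emph{record}: an increasing sequence of stages $t_1<\dots<t_i$, initially empty, with a $D$-circuit for the certificate of each entry. The record stands for the sequence of polynomials $(P_{t_1}^{(b)},\dots,P_{t_i}^{(b)})$, and it is \emph{full} when $i=n_j$. The algorithm also keeps a \emph{bar} $\beta_j\le T$, with a $D$-circuit for $f_{\beta_j}$.

To \emph{refresh} level $j$, apply Lemma~\ref{list} to its record with length $m_j$ and block length $b$. Then apply Lemma~\ref{check} to every circuit in the list. Set $\beta_j$ to the maximum of $0$, the entries of the record, and the numbers returned by the checks.

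The algorithm first refreshes all levels. Then it repeats the following \emph{round}.
\begin{enumerate}
\item Let $\beta=\max_j\beta_j$. If $\beta=T$, evaluate $f_T$ at the designated gate and output the result. Otherwise put $t=\beta+1$.
\item For each level $j$ such that $\rd tj>\beta_j$, do the following. Obtain a circuit for $P_{\rd tj}$ from the circuit for $f_\beta$ by Lemma~\ref{step}, and append $\rd tj$ to record $j$. If this record is now full, stop with failure. Otherwise refresh level $j$.
\end{enumerate}

\section{Correctness}\label{sec_cor}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{lin} and~\ref{pol}]
For Theorem~\ref{pol} we have $T\le\poly(n)$, and it suffices to apply Lemma~\ref{step} $T$ times, starting from $f_0=0$. We turn to Theorem~\ref{lin}.

Every round appends an entry to record $0$, since $\rd t0=t>\beta_0$. So there are at most $n_0$ rounds. All stored circuits have size bounded by a fixed polynomial, and hence the running time is polynomial.

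With high probability no subroutine errs, and every list contains circuits for \emph{all} exposed certificates. Indeed, there are polynomially many calls and only $T+1=n^{O(\log n)}$ certificates. Assume this from now on. Any output is then correct, and it remains to exclude failure. Suppose that record $j$ becomes full, and let $\mathbf Q$ be its sequence of $m_j$ polynomials.

{\bf First claim:} $\Phi_{m_j}(\mathbf Q)>0$. Consider an entry $s$ at the moment when it is appended. If $P_s$ were exposed after the preceding part of the record, the latest refresh of level $j$ would have found it and made $\beta_j\ge s$. But only numbers above $\beta_j$ are appended. Therefore each of the $m_j$ polynomials decreases $\Phi_{m_j}$ by less than $1/(2m_j)$. The initial value is at least $1/2$, and the claim follows.

{\bf Second claim:} given $x$ and $j$, the record has a description of at most $24an_j$ bits. Let $V_i$ be the set of values of $\rd ti$ over all rounds, including the last one. In a completed round there are two possibilities for a level $i<J$:
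\begin{itemize}
\item $\rd ti$ was appended to record $i$;
\item $\rd ti\le\beta_i<t$, and then $\rd ti=\rd{\beta_i}i$.
\end{itemize}
Record $i$ has at most $n_i$ entries, and its bar has taken at most $n_i$ values. The last round adds at most one more element, so $|V_i|\le2n_i+1\le3n_i$.

The sets $V_J=\{0\},V_{J-1},\dots,V_j$ are the levels of a tree, in which the parent of $\rd ti$ is $\rd t{i+1}$. Apart from the root, it has at most $3\sum_{i\ge j}n_i<6n_j$ vertices. A vertex is determined by its parent and one digit. We spend $a$ bits per vertex on this digit, two bits on a depth-first traversal of the tree, and one bit to say whether the vertex is an entry of record $j$. The record is increasing, so it is determined by the set of its entries. The total length is at most $6n_j(a+3)\le24an_j$.

By the second claim, every string produced from $\mathbf Q$ has complexity at most
$$24an_j+2\ell^2+O(n)\le26an_j<\alpha m_j .$$
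None of these strings is in $D$, contrary to the first claim.
\end{proof}

Note that the algorithm is the same for all $D$. It is correct for all $n$ above a constant independent of $D$, provided that $D$ satisfies our two requirements at the lengths $m\ge n$.

\section{Definition of the marking procedure}\label{sec_mark}

Let $r=2^h$ with $h\ge1$. Consider an algorithm $\mathcal A$ that uses a random string $\omega\in\{0,1\}^r$, makes exactly $r$ adaptive queries from a finite set $\mathcal Q$, and outputs a bit. Each query is answered ``marked'' or ``unmarked''.

We mark elements of $\mathcal Q$ while $\mathcal A$ runs, and never remove a mark. Our decisions depend on random choices of our own, called \emph{seeds}, but not on $\omega$. Every query is answered according to the marks present at that moment. We call this the \emph{online run}.

Fix initial weights $p_0\colon\mathcal Q\to(0,1]$. For given seeds, the current \emph{weight} of $q$ is
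$$p(q):=p_0(q)+\E_\omega[\text{number of times $q$ has been asked while unmarked}].$$
For a set $B$ we write $p(B)=\sum_{q\in B}p(q)$. The weight of a marked element no longer changes, and each query increases $p(\mathcal Q)$ by at most $1$.

Put $W=128r^2$. Choose an integer $\lambda\ge1$ and a power of two $\tau\ge2$ with $\tau^\lambda=W$. From now on $N=64\tau$. We define a procedure $\mathrm{Play}(I)$ that handles the queries with numbers in a dyadic interval $I\subseteq\{1,\dots,r\}$, once all earlier queries have been handled. The \emph{growth} $g(q)\ge1$ is the weight of $q$ after $I$ divided by its weight $p(q)$ before $I$.

\begin{enumerate}
\item Let $I=\{i\}$. Put $\pi(q)=\Pr_\omega[\text{query $i$ is }q]$. Mark all unmarked $q$ with $p(q)+\pi(q)>Wp(q)$. Then answer query $i$.

\item Let $I$ have halves $I_1,I_2$. For $s=1,\dots,N$, \emph{trial} $s$ consists of marking a set $B_s$ and then running $\mathrm{Play}(I_1)$ and $\mathrm{Play}(I_2)$. All trials start from the same state. The sets $B_s$ and the numbers $Y_s(q)$ are defined by induction on $s$:
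\begin{align*}
B_s&:=\{q\text{ unmarked} : Y_1(q)+\dots+Y_{s-1}(q)>N\tau\},\\
Y_s(q)&:=\E\,\lfloor g(q)^{1/\lambda}\rfloor\quad\text{in trial }s .
\end{align*}
The expectation is over the seeds used inside the trial. The procedure chooses a uniform seed $s\in\{1,\dots,N\}$ and performs trial $s$ only.
\end{enumerate}

We run $\mathrm{Play}(\{1,\dots,r\})$ and denote the final set of marked elements by $S$.

\begin{lemma}\label{mark}
The final weights have the following properties.
\begin{enumerate}
\item For every choice of the seeds, $p(S)\le1/100$.
\item For every $q$, we have $\E\,(p(q)/p_0(q))^{1/\lambda}\le6\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We show that the elements marked directly by $\mathrm{Play}(I)$ have total weight at most $|I|/(W-1)$. If $I=\{i\}$, each of them satisfies $(W-1)p(q)<\pi(q)$, and $\sum_q\pi(q)=1$.

Otherwise they belong to $B_N$, since the sets $B_s$ increase. For $q\in B_N$ the average of $Y_1(q),\dots,Y_N(q)$ exceeds $\tau$. Hence $\E\,g(q)^{1/\lambda}>\tau$ in $\mathrm{Play}(I)$, and Jensen's inequality gives $\E\,g(q)>W$. So the expected increase of the weight of $q$ exceeds $(W-1)p(q)$. The total increase is at most $|I|$, and therefore $p(B_N)\le|I|/(W-1)$.

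The dyadic intervals have total length $(h+1)r\le r^2$. Thus $p(S)\le r^2/(W-1)\le1/100$.

(2) We prove by induction on $|I|$ that $\E\,g(q)^{1/\lambda}\le6\tau$ in $\mathrm{Play}(I)$, from every starting state. For $|I|=1$ we have $g(q)\le W=\tau^\lambda$. If $q$ is already marked, then $g(q)=1$.

Let $|I|>1$ and let $q$ be unmarked. The growth in a trial is the product of the growths in the two halves. Applying the induction hypothesis to the second half, conditionally on the first, and then to the first half, we get $Y_s(q)\le36\tau^2$.

Let $s_0$ be the last index with $q\notin B_{s_0}$; it exists because $B_1=\emptyset$. The terms $Y_s(q)$ with $s<s_0$ add up to at most $N\tau$. For $s>s_0$ the element $q$ is marked in advance, so $Y_s(q)=1$. Consequently
\begin{equation}\label{avg}
\frac1N\sum_{s=1}^NY_s(q)\le\tau+\frac{36\tau^2}N+1\le3\tau .
\end{equation}
It remains to note that $y\le2\lfloor y\rfloor$ for $y\ge1$.
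\end{proof}

\begin{lemma}\label{depth}
Suppose that $r\le\poly(n)$, that $\mathcal A$ runs in polynomial time, and that the initial weights are powers of two computable in polynomial time. Then the acceptance probability of the online run, over $\omega$ and the seeds, is computed by a recursive procedure as in Lemma~\ref{rec} with depth at most $(3N)^h+1$.
\end{lemma}
\begin{proof}
There is one seed for each dyadic interval of length greater than $1$, so an assignment of all seeds has polynomial length. The recursive procedure receives an interval $I$, the seeds chosen before $\mathrm{Play}(I)$ starts, an index $s$ and an element $q$. It decides whether $q\in B_s$ or, if $|I|=1$, whether $q$ gets marked at $I$.

To do this, it goes through the trials $s'<s$, the seeds inside them, and all $\omega$. It simulates the online run, using subcalls to find out which elements are marked. For $|I|=1$ it only goes through all $\omega$. The weights and the numbers $Y_{s'}(q)$ are dyadic rationals of polynomial length, and they are computed exactly in polynomial space.

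To bound the depth, define an ordered list of \emph{tasks} for each interval. For $|I|=1$ there is one task. Otherwise we list, for $s=1,\dots,N$ in turn, a task ``$B_s$'', then the tasks of $I_1$, and then the tasks of $I_2$. The list for the whole computation has length $K_h$, where $K_0=1$ and $K_h=N(1+2K_{h-1})\le(3N)^h$.

Each call corresponds to one task of this list, determined by $I$, $s$, and the seeds of the intervals strictly containing $I$. A subcall concerns either marks made before $I$ or marks made in an earlier trial of $I$. In both cases it corresponds to an earlier task. Hence the depth is at most $K_h$. One more call sums over all seeds and all $\omega$.
\end{proof}

\section{Upper bounds for dense sets}\label{sec_up}

\begin{proposition}\label{up}
Let $\theta(m)=\alpha m$ with rational $0<\alpha<1$, or let $\theta(m)=\sqrt m$. Let $Z$ be any set with at most $2^{\lceil\theta(m)\rceil}$ strings of each length $m$. Suppose that $L\in\BP^D$ for every dense $D$ disjoint from $Z$. Then $L\in\AQ$ in the first case, and $L\in\PS$ in the second.
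\end{proposition}

Taking for $Z$ the set of nonrandom strings, and increasing $\alpha$ if necessary, we obtain the upper bounds in Theorems~\ref{lin} and~\ref{pol}. Taking for $Z$ the union of the ranges of the functions $G_m$, we obtain Corollary~\ref{gen}, since a dense set disjoint from $Z$ distinguishes with advantage at least $1/2$.

\begin{proof}
{\bf One machine for all oracles.} Choose $m_0$ so that $2^{\lceil\theta(m)\rceil}\le2^m/8$ for $m\ge m_0$. Call an oracle \emph{good from} $m'$ if, at every length $m\ge m'$, it avoids $Z$ and contains at least half of the strings. We claim that there are $m'\ge m_0$ and a probabilistic polynomial-time machine $M$ that asks no query shorter than $m'$ and decides $L$, with error at most $1/3$, with every oracle good from $m'$.

Otherwise we build $D$ by finite extensions, leaving it empty below length $m_0$. Suppose that $D$ has been fixed below length $m'$. Take the next clocked machine and build these answers into it. It fails on some input with some oracle good from $m'$. Copy this oracle into $D$ at length $m'$ and at all greater lengths that the machine can ask on that input. The resulting $D$ is dense and avoids $Z$, but $L\notin\BP^D$. This contradiction proves the claim.

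{\bf Parameters.} Let $r=2^h=\poly(n)$ be at least $n$ and at least the running time of $M$.
\begin{itemize}
\item If $\theta(m)=\alpha m$, put $\lambda=1$, $\tau=W$ and $m_*=5h/(1-\alpha)$.
\item If $\theta(m)=\sqrt m$, put $\lambda=2h+7$, $\tau=2$ and $m_*=9\lambda^2$.
\end{itemize}
A string of length $m\in[m',r]$ is \emph{short} if $m\le m_*$, and \emph{long} otherwise. In both cases
\begin{equation}\label{long}
m/\lambda-\theta(m)\ge5h\qquad\text{for }m>m_* .
\end{equation}
Let $\mathcal X$ be the family of sets of short strings that have at most $2^{\lceil\theta(m)\rceil}$ elements of each length $m$. Since $\theta(m_*)=O(h)$, these sets have polynomial size. The set $X_*$ of short strings of $Z$ belongs to $\mathcal X$.

For $X,X'\in\mathcal X$, let $\mathcal A_{X,X'}$ simulate $M$ on $x$ as follows. A short query gets the answer ``in $D$'' if and only if it is outside $X\cup X'$. A long query is passed to the marking procedure, and gets the answer ``in $D$'' if and only if it is unmarked. We add dummy queries so that exactly $r$ queries are passed. Here $\mathcal Q$ is the set of long strings and $p_0(q)=2^{-|q|}$.

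{\bf The online run is correct if $X_*\in\{X,X'\}$.} Fix the seeds, and let $D$ be the complement of $X\cup X'\cup S\cup Z$. At a short length the excluded strings form a fraction at most $1/4$. At a long length they form a fraction at most $1/8+1/100$, because $p_0(S)\le p(S)\le1/100$. At greater lengths only $Z$ is excluded. Thus $D$ is good from $m'$, and $M^D$ outputs $L(x)$ with probability at least $2/3$.

For the same $\omega$, the online run differs from the run of $M^D$ only if it asks an element of $S\cup Z$ while that element is unmarked. The probability of this event is at most $p(S)+p(Z\cap\mathcal Q)$.

We always have $p(q)\le2r$, and hence $p(q)\le2r\,p(q)^{1/\lambda}$. By Lemma~\ref{mark}(2),
$$\E\,p(q)\le12r\tau\,2^{-|q|/\lambda}=O(r^3)\cdot2^{-|q|/\lambda}.$$
There are at most $r$ long lengths, so~\eqref{long} gives $\E\,p(Z\cap\mathcal Q)=O(r^4)\cdot2^{-5h}\le1/100$. Averaging over the seeds, we see that the online run outputs $L(x)$ with probability at least $2/3-2/100>1/2$.

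{\bf Deciding $L$.} We remove the dependence on $X_*$ by a game, in the spirit of~\cite{afg,hw}:
$$x\in L\iff\exists X\in\mathcal X\ \forall X'\in\mathcal X:\ \Pr[\text{the online run of $\mathcal A_{X,X'}$ accepts}]>1/2 .$$
Indeed, take $X=X_*$ if $x\in L$, and $X'=X_*$ otherwise. The right-hand side does not mention $Z$. By Lemmas~\ref{rec} and~\ref{depth}, it is decided by an alternating machine in polynomial space and time $(3N)^h\poly(n)$.

In the first case $N=\poly(n)$, so the time is $n^{O(\log n)}$. In the second case $N=128$, so the time is polynomial and $L\in\PS$.
\end{proof}

\section{Approximations of complexity}\label{sec_apx}

\begin{proof}[Proof of Theorem~\ref{apx}]
{\bf If $L\in\AQ$.} For an $e$-approximation $F$ put $D=\{q:F(q)\ge3|q|/5\}$. For all $m$ above a constant independent of $F$, this set contains every string of length $m$ with complexity at least $m-1$, and hence at least half of all strings of length $m$. Its elements of length $m$ have complexity at least $3m/5-m/3>m/4$. So the algorithm of Section~\ref{sec_alg} with $\alpha=1/4$ decides $L$. It is honest, since its queries have length at least $n$.

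{\bf If $L$ is decidable and has an honest reduction $M$.} Let $\mathcal A$ simulate $M$ on $x$. For each query $q$ it asks about all pairs $(q,k)$ with $0\le k<|q|$. It returns to $M$ the least $k$ for which $(q,k)$ is marked, or $|q|$ if there is no such $k$. We pad the number of queries to $r=2^h=\poly(n)$, where $r$ is also at least $n$ and at least the running time of $M$. Put $p_0(q,k)=2^{-k}$, $\lambda=1$ and $\tau=W$.

Now a mark on $(q,k)$ must guarantee that $q$ has low complexity, so it should depend on few seeds. We therefore modify the marking procedure. The \emph{context} of an interval $I$ is the tuple $\rho$ of seeds of the intervals strictly containing $I$. It has at most $h\log N=O(h^2)$ bits.

In $\mathrm{Play}(I)$, we compute the weights before and after $I$, and the probabilities $\pi$, by conditioning on $\rho$ only. That is, we average over $\omega$ and over all the other seeds. Then the growth $g(u)$ of a pair $u$ is a number determined by $I$ and $\rho$. We let $Y_s(u)$ be the growth conditional on $\rho$ and on the seed $s$ of $I$, without rounding. The two marking rules stay the same, except that we drop the condition ``unmarked''. Marking a pair a second time has no effect.

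The past does not depend on the seed of $I$, so $g(u)$ is the average of the numbers $Y_s(u)$. Each $Y_s(u)$ is the product of the growths in $I_1$ and $I_2$ in the context $(\rho,s)$, and it equals $1$ when $u\in B_s$. The computation~\eqref{avg} now gives, by induction,
\begin{equation}\label{grow}
g(u)\le3W .
\end{equation}
Let $B^{I,\rho}$ be the set $B_N$ or, if $|I|=1$, the set selected by the first rule. It contains all pairs marked directly by $\mathrm{Play}(I)$. As in Lemma~\ref{mark}(1), the weights before $I$ satisfy
\begin{equation}\label{small}
p(B^{I,\rho})\le|I|/(W-1).
\end{equation}
The proof of Lemma~\ref{depth} also applies. The extra averaging is over seeds of intervals that are already completed, and all tasks of those intervals come earlier in the list. Hence the language $L'$ of inputs that the online run accepts with probability greater than $1/2$ is in $\AQ$.

We show that $L'(x)=L(x)$ whenever $\C(x)=O(\log n)$ and $n$ is large. There are two bad events.
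\begin{enumerate}
\item Some pair is asked while unmarked and is marked later. By~\eqref{small}, averaged over $\rho$ and summed over $I$, this has probability at most $1/100$.
\item Some pair $(q,k)$ with $\C(q)<k-4h$ is asked while unmarked. For each $k<r$ there are fewer than $2^{k-4h}$ such pairs. By~\eqref{grow} for the whole computation, the probability is at most $r\cdot2^{-4h}\cdot3W\le1/100$.
\end{enumerate}
Fix the seeds. Let $F_S(q)$ be the least $k<|q|$ with $(q,k)\in S$, or $|q|$ if there is none. Put $F(q)=F_S(q)$ when $|F_S(q)-\C(q)|\le e(|q|)$, and $F(q)=\C(q)$ otherwise. Then $F$ is an $e$-approximation.

Suppose that neither bad event occurs, and let $q$ be a query of $M$ in the online run. As the first event does not occur, its answer is $F_S(q)$. As the second does not occur, $F_S(q)\le\C(q)+4h+1$.

For the opposite inequality, note that~\eqref{small} implies $p_0(B^{I,\rho})\le1$. So for each $k$ the set $B^{I,\rho}$ contains at most $2^k$ pairs of the form $(q,k)$. This set is computable from $x$, $I$ and $\rho$. Thus every marked pair $(q,k)$ satisfies $\C(q)\le k+O(\C(x)+h^2)$. Together with $\C(q)\le|q|+O(1)$, this gives $\C(q)\le F_S(q)+O(\log^2n)$.

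By honesty $e(|q|)=\omega(\log^2n)$, and therefore $F_S(q)=F(q)$. So outside the bad events the online run coincides with the run of $M^F$. Averaging over the seeds, we find that it outputs $L(x)$ with probability at least $2/3-2/100$.

We finish with the least-counterexample argument used in~\cite{ss}. Both $L$ and $L'$ are decidable. If they differ at length $n$, the first string of this length on which they differ has complexity at most $\log n+O(1)$. We have just shown that this is impossible for large $n$. Hence $L$ and $L'$ differ on finitely many inputs, and $L\in\AQ$.
\end{proof}

\end{document}
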